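\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cN}{\mathcal{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The Milnor conjecture and quadratic curvature decay]{Counterexamples to the Milnor Conjecture with Quadratic Curvature Decay}
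\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge5$ we build a smooth complete manifold $(M^n,g,p)$ with $\Ric>0$ and $\pi_1(M)=\dQ/\dZ$ whose curvature tensor satisfies $|\Rm|\le C\,d(p,\cdot)^{-2}$. The six-dimensional example of Bru\`e, Naber and Semola has decay $d(p,\cdot)^{-2+\eta}$ for a prescribed $\eta>0$. The exponent $2$ is optimal, since any larger one forces finite generation. Our manifolds are torus bundles over four-dimensional orbifolds. The main new point is a way to recover, on local covers, the volume density that is lost each time the fundamental group is extended.
\end{abstract}

\maketitle

\section{Introduction}

We prove that a complete manifold with positive Ricci curvature can have an infinitely generated fundamental group even when its full curvature tensor decays at the scale invariant rate:

\begin{theorem}\label{t:main}
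Let $n\ge5$ and let $\Gamma$ be any subgroup of $\dQ/\dZ$. There exists a smooth complete noncompact Riemannian manifold $(M^n,g,p)$ such that
\begin{enumerate}
\item $\Ric>0$,
\item $\pi_1(M)\cong\Gamma$,
\item $\displaystyle|\Rm|(x)\le\frac{C(n)}{(1+d(p,x))^2}$ for every $x\in M$.
\end{enumerate}
If $n\ge6$, then $\Gamma$ may also be any subgroup of $\dQ$.
\end{theorem}

\begin{remark}
The exponent is optimal. By Abresch \cite{Abresch}, a complete manifold with $\sec\ge-\kappa(d(p,\cdot))$, where $\kappa\ge0$ is nonincreasing and $\int^\infty r\kappa(r)\,dr<\infty$, has finite topological type. Thus decay of order $d^{-2-\eta}$, or even $d^{-2}(\log d)^{-1-\eta}$, implies that $\pi_1(M)$ is finitely generated.
\end{remark}

\begin{remark}
The constant in (3) does not depend on $\Gamma$. The statement for subgroups does not follow from the one for $\dQ/\dZ$, because curvature decay does not pass to infinite covers.
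\end{remark}

Milnor \cite{Milnor} conjectured that $\pi_1(M)$ is finitely generated whenever $M$ is complete with $\Ric\ge0$. This is true in dimensions two and three \cite{CohnVossen,Liu}. Bru\`e, Naber and Semola found counterexamples in dimension seven \cite{BNS7} and then in dimension six \cite{BNS6}. By \cite[Theorem 1.1]{BNS6}, the latter can be built with $\pi_1=\dQ/\dZ$ and $|\Rm|\le C(\eta)d^{-2+\eta}$, for any $\eta>0$. Wu and Yan \cite{WuYan} have since obtained examples with $\Ric>0$ realizing the Pr\"ufer $2$-group in dimension four and every subgroup of $\dQ/\dZ$ in dimension five. Their existence theorems assert no curvature decay. Theorem \ref{t:main} reaches the endpoint $\eta=0$ of \cite{BNS6}, and does so already in dimension five.

At the endpoint the curvature bound is scale invariant, and it enters several finiteness theorems. For instance, Sha and Shen \cite{ShaShen} proved that $\Ric\ge0$ and $\sec\ge-Cd^{-2}$ imply finite topological type under suitable hypotheses on volume growth. Jiang and Yang \cite{JY1,JY2} showed that without such hypotheses the higher Betti numbers can be infinite. We know of no earlier example with $\Ric\ge0$ and infinitely generated fundamental group that satisfies even this one-sided bound.

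\medskip

As in \cite{BNS7,BNS6}, we alternate between two operations. The first extends a cyclic group by gluing several copies of the previous space into a background. The second untwists the new action, so that the first can be repeated. In \cite{BNS6} the $j$-th stage contains a factor $S^3$ whose radius, relative to the distance from $p$, tends to zero with $j$. This is the source of the loss $\eta$. It reflects the Bishop--Gromov inequality: each stage uses up a part of the volume density.

Curvature, however, is controlled by the geometry of \emph{local} covers. We construct Ricci positive cobordisms from a cone over $S^3$ of density $\theta$ to the $\dZ_m$-quotient of a cone over $S^3$ of density almost $m\theta$. They come from Gibbons--Hawking metrics with cone angles, which we smooth. The density on the cover can therefore be restored infinitely often. A variant of the Euclidean algorithm then untwists any of the relevant cyclic actions using thirteen fixed cobordisms. Together with a group extension step whose curvature bounds are independent of the number of copies, this produces a four-dimensional orbifold with the desired properties. A torus bundle over it is the smooth manifold $M$.

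\medskip

Two problems remain open here. The torus fiber is needed to remove the orbifold singularities, so we do not decide whether five is the least possible dimension.

\begin{question}
Is $\pi_1(M^4)$ finitely generated if $M^4$ is complete with $\Ric\ge0$ and $|\Rm|\le Cd^{-2}$?
\end{question}

Also, the example of \cite{BNS6} has universal cover $S^3\times\dR^3$, noncollapsed unit balls, and controlled volume along two sequences of radii. We claim none of these properties for the present examples.

\begin{question}
Can $\pi_1(M)$ be infinitely generated if $\Ric\ge0$, $|\Rm|\le Cd^{-2}$ and $\inf_x\Vol(B_1(x))>0$?
\end{question}

Section \ref{s:induction} builds the orbifold, assuming two propositions on the existence of building blocks. Section \ref{s:topology} defines $M$ and computes its fundamental group. Section \ref{s:curvature} defines the metric and proves the curvature estimates. Section \ref{s:prelim} collects known tools, which are used in Section \ref{s:blocks} to prove the two propositions.

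\section{Inductive Construction for Theorem \ref{t:main}}\label{s:induction}

\subsection{Decomposing the group}

A subgroup $\Gamma\le\dQ/\dZ$ is an increasing union of finite cyclic groups. We fix integers $k_1,k_2,\ldots\ge1$ such that these groups have orders $k_1\cdots k_i$. Any increasing union of cyclic groups of the same orders is isomorphic to $\Gamma$. Subgroups of $\dQ$ are treated at the end of Section \ref{s:topology}.

\subsection{The building blocks}

Let $T^2=\dR^2/\dZ^2$ act on $S^3\subset\dC^2$ by $(x,y)\cdot(z_1,z_2)=(e^{2\pi ix}z_1,e^{2\pi iy}z_2)$. Write $H\subset T^2$ for the diagonal circle and $\dZ_m\subset H$ for its subgroup of order $m$.

Let $D_m\to\CP^1$ be the disc bundle whose boundary is the circle bundle $S^3/\dZ_m\to\CP^1$. It is simply connected, and $T^2/\dZ_m$ acts on it effectively. We denote by $F_1$ the zero section, and by $F_0,F_2$ the fibers over $[0:1]$ and $[1:0]$. The surfaces $F_0,F_1,F_2$ are fixed by the circles with generators $(1,0)$, $(\frac1m,\frac1m)$, $(0,1)$. At $o=F_0\cap F_1$ the isotropy representation is
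\[
P_m:T^2\to T^2,\qquad P_m(x,y)=(x-y,\,my),\qquad\ker P_m=\dZ_m .
\]
The restriction of $P_m$ to $H$ is the isotropy representation of $H$ at every point of $F_1$.

We call a boundary component of a Riemannian $4$-manifold \emph{warped}, with \emph{link} $(S^3,\sigma)$ and \emph{slope} $c>0$, if near it the metric is $dt^2+\varphi(t)^2\sigma$, where $\varphi''<0$ and $\varphi'=c$ on the boundary. It is \emph{inner} if $\partial_t$ points into the manifold, and \emph{outer} otherwise. Its \emph{density} is
\[
c^3\,\Vol(\sigma)/\Vol(g_{S^3}),
\]
which does not change if a constant factor is moved from $\varphi^2$ to $\sigma$. The boundary is \emph{round} if $\sigma=g_{S^3}$ and $c<1$. The boundary value of $\varphi$ is then its \emph{radius}.

\begin{definition}
A \emph{block} is the complement $Z$ in $D_m$ of finitely many balls centered on $F_1$, with a smooth metric of positive Ricci curvature. We require the boundaries of the balls to be round inner boundaries of radius one, and $\partial D_m$ to be the $\dZ_m$-quotient of a round outer boundary. The block has \emph{type} $(\theta,\theta')$ if the inner densities are less than $\theta$ and the outer density is greater than $\theta'$.
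\end{definition}

The outer density and the outer radius $\rho_+$ are measured on the cover $S^3$. We write $d_-$ for the distance to the union of the inner boundaries. Symmetries will act on the outer link in the standard way, and stabilizers will act on the inner links through $P_m$. The next two propositions are proved in Section \ref{s:blocks}.

\begin{proposition}[Toric blocks]\label{p:toric}
Let $m\ge1$, $0<\theta'<\frac14$ and $\theta>\theta'(1+4\theta')/m$. There is a $T^2$-invariant block of type $(\theta,\theta')$ obtained from $D_m$ by removing one ball centered at $o$.
\end{proposition}

\begin{proposition}[Branching blocks]\label{p:branch}
Let $m\ge2$, $\theta>2/m$ and $\theta'<1$. For each $k\ge1$ there is a block of type $(\theta,\theta')$, invariant under $T_k=\{(x,y):k(x-y)=0\}$, obtained from $D_m$ by removing $k$ balls whose centers are equally spaced on a circular $T^2$-orbit in $F_1$. Up to scaling, its boundary collars do not depend on $k$. Moreover
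\begin{equation}\label{e:control}
|\Rm|\le C(1+d_-)^{-2},\qquad 1+d_-\le C\rho_+ ,
\end{equation}
with $C$ independent of $k$.
\end{proposition}

\subsection{The steps of the inductive construction}

Put $\theta_i=10^{-2}(21/20)^{-i}$ and note that $\theta_{12}>1/200$. By the propositions we can fix, once and for all,
\begin{itemize}
\item toric blocks with $m=1$ of types $(\theta_i,\theta_{i+1})$, for $0\le i\le11$;
\item a toric block with $m=3$ of type $(\theta_{12},\theta_0)$;
\item branching blocks with $m=3^6$ of type $(\theta_{12},\theta_0)$, for all $k\ge1$.
\end{itemize}
They satisfy \eqref{e:control} with a common constant, and have finitely many collars up to scaling.

Let $Z_0=B_0$ be a convex ball in a round $4$-sphere whose boundary has radius one and density greater than $\theta_0$. Let $A_0$ be the trivial group. For $j\ge1$ we shall choose a block $Z_j\subset D_{m_j}$ from the list and a finite group $A_j\subset T^2$ such that:
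\begin{enumerate}
\item[(I1)] $A_j$ is cyclic and contains $\dZ_{m_j}$. It acts isometrically on $Z_j$, and transitively on the set of inner boundaries.
\item[(I2)] $P_{m_j}$ maps the stabilizer of an inner boundary onto $A_{j-1}$, possibly after exchanging the two coordinates of $\dC^2$.
\item[(I3)] The inner density of $Z_j$ is less than the outer density of $Z_{j-1}$.
\end{enumerate}
Set $G_j=A_j/\dZ_{m_j}$, and use (I2) to regard $A_{j-1}$ as a subgroup of $G_j$. The orbifold $B_j=Z_j/G_j$ has inner boundary $S^3/A_{j-1}$ and outer boundary $S^3/A_j$. We join $B_j$ to $B_{j+1}$ by a neck $\cN_j\cong[0,1]\times S^3/A_j$ and define
\[
X=B_0\cup\cN_0\cup B_1\cup\cN_1\cup\cdots .
\]

For coprime integers $a,b$ let $S_{a,b}=\{(x,y)\in T^2:ax+by=0\}$. This is a circle, so its finite subgroups are cyclic. Call $(a,b)$ \emph{reduced} if $a,b$ are positive and coprime, $3\nmid a$, and $\frac12<\frac ba\le\frac32$.

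We take for $Z_1$ the toric block of type $(\theta_0,\theta_1)$, with $A_1$ trivial. We then perform the following two steps for $k=k_1,k_2,\ldots$ in turn.

\subsubsection{Step 1: Extending the group}
Suppose that $A_{j-1}\subset S_{1,0}$ has order $N$. Let $Z_j$ be the branching block with $k$ balls and $m=3^6$. Let $A_j\subset T_k$ be generated by
\[
\Big(\frac1{kmN}+\frac1k,\ \frac1{kmN}\Big).
\]
This element has order $kmN$ and permutes the balls cyclically. The stabilizer of a ball is $A_j\cap H=\dZ_{mN}$, which $P_m$ maps onto $A_{j-1}$. So (I1) and (I2) hold, and $[G_j:A_{j-1}]=k$.

Choose a prime $a>2kmN$ and an integer $b\in[a-kmN,a)$ with $a(1+mN)+b\equiv0$ modulo $kmN$. Then $(a,b)$ is reduced and $A_j\subset S_{a,b}$.

\subsubsection{Step 2: Untwisting the action}
We must now return to the circle $S_{1,0}$. When $Z_j$ is a toric block we put $A_j=P_m^{-1}(A_{j-1})$, so that $G_j=A_{j-1}$. Since
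\[
P_m^{-1}(S_{a,b})=\{(x,y):ax+(mb-a)y=0\},
\]
the block performs the \emph{$m$-move} $(a,b)\mapsto(a,mb-a)$. Exchanging the coordinates performs the \emph{swap} $(a,b)\mapsto(b,a)$.

\begin{lemma}\label{l:euclid}
Every reduced pair can be carried to $(1,0)$ by $1$-moves, $3$-moves and swaps, through coprime pairs, with at most twelve $1$-moves in any stretch that contains no $3$-move.
\end{lemma}

\begin{proof}
Let $(a,b)$ be reduced with $a>1$. A $3$-move followed by at most two $1$-moves gives a reduced pair $(a,b')$ with $b'\equiv3b$ modulo $a$. Under repetition of this operation the fractional part $\xi\in(0,1)$ of $b/a$ is tripled modulo one. Its orbit is periodic, because $3\nmid a$.

The orbit meets $(\frac13,\frac89]$. Indeed, its largest element exceeds $\frac13$. If that element exceeds $\frac89$, then $1-\xi$ keeps tripling until it lies in $[\frac19,\frac13)$.

Apply the operation, at least once, until $\xi\in(\frac13,\frac89]$. At most one further $1$-move gives $b=\xi a$. If $3\nmid b$, swap to $(b,a)$. If $3\mid b$, use two swaps and a $1$-move to reach $(a-b,b)$. In both cases the first entry is now less than $a$ and prime to $3$, and the ratio of the second entry to the first lies in $(\frac12,8]$. At most seven $1$-moves make the pair reduced. Since the last $3$-move we have used at most $2+1+1+7=11$ of the $1$-moves.

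Repeat until the first entry is $1$. The pair is then $(1,1)$, and a last $1$-move gives $(1,0)$.
\end{proof}

We attach toric blocks according to the lemma. For the $i$-th $1$-move after a $3$-move we use the block of type $(\theta_{i-1},\theta_i)$. Coprimality gives (I1), and the choice of types gives (I3), also for the branching block that comes next. The last group lies in $S_{1,0}$, so Step 1 applies again. This completes the construction of $X$.

\section{The topology of the example}\label{s:topology}

\subsection{The orbifold fundamental group}

\begin{lemma}\label{l:orb}
$\pi_1^{\rm orb}(X)\cong\Gamma$.
\end{lemma}

\begin{proof}
Let $\Gamma_j=\pi_1^{\rm orb}(B_0\cup\cN_0\cup\dots\cup B_j)$. Assume inductively that the outer boundary induces a surjection $A_{j-1}\to\Gamma_{j-1}$, with kernel $K$. As $Z_j$ is simply connected, $\pi_1^{\rm orb}(B_j)=G_j$. The two boundaries of $B_j$ induce the inclusion $A_{j-1}\to G_j$ and the projection $A_j\to G_j$. By van Kampen's theorem $\Gamma_j=G_j/K$.

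Hence $A_j\to\Gamma_j$ is onto, $\Gamma_j$ is cyclic, and $\Gamma_{j-1}$ injects into $\Gamma_j$ with index $[G_j:A_{j-1}]$. This index is $1$ for a toric block and $k_i$ for the $i$-th branching block. The lemma follows by passing to the direct limit.
\end{proof}

\subsection{A torus bundle with smooth total space}

Characters will take values in $\dR/\dZ$. Given a character $\chi$ of $G_j$ and $e\in\dZ$, consider the circle bundle
\[
(S^3\times\dR/\dZ)/H\to\CP^1,\qquad (h,h)\cdot(z,w)=((h,h)\cdot z,\ w+eh).
\]
Let $\gamma=(x,y)\in A_j$ act on it by $[z,w]\mapsto[\gamma z,\,w+\chi(\gamma)+ey]$. The subgroup $\dZ_{m_j}$ acts trivially. Pulling back to $Z_j$, we obtain a $G_j$-equivariant circle bundle $L(\chi,e)$. The formula shows the following.
\begin{enumerate}
\item[(a)] $G_j$ acts on the fibers over the two poles of $\CP^1$ by $\chi$ and by $\chi+e(y-x)$. Elements of $H$ act on every fiber by $\chi$, and the other elements fix only the poles. So if these two characters are faithful, then $G_j$ acts freely on $L(\chi,e)$.
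\item[(b)] Over an inner boundary the bundle is equivariantly a product, with character $\chi|_{A_{j-1}}$, because it extends over the removed ball.
\item[(c)] Over the cover $S^3$ of the outer boundary it is a product, with character $\chi+ey$ of $A_j$.
\end{enumerate}

We can therefore build a circle orbibundle over $X$ as follows. Start with the trivial bundle over $B_0$. Given the character $\chi_{j-1}$ of $A_{j-1}$ that describes the bundle on $\cN_{j-1}$, extend it to a character $\chi$ of $G_j$. Choose an integer $e_j$, attach $L(\chi,e_j)$, and put $\chi_j=\chi+e_jy$.

\begin{lemma}\label{l:free}
The choices can be made so that $e_1=1$ and $G_j$ acts freely on $L(\chi,e_j)$ for all $j$.
\end{lemma}

\begin{proof}
We keep $\chi_j$ faithful. For $j=1$ the groups are trivial and we may take $e_1=1$. Let $j>1$. Since $G_j$ is cyclic, $\chi_{j-1}$ extends to a faithful character $\chi$. If $m_j=1$, take $e_j=0$.

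Otherwise $m_j$ is a positive power of $3$. Choose $e_j\equiv\pm1$ modulo $3$, divisible by every other prime that divides $|A_j|$. Faithfulness can be tested on elements of prime order. On those of order different from $3$, both $\chi+e_jy$ and $\chi+e_j(y-x)$ agree with $\chi$ and do not vanish. The elements of order $3$ in the cyclic group $A_j$ lie in $\dZ_{m_j}$, and there $\chi+e_jy=e_jy\ne0$. Finally, if $\gamma\in G_j$ has order $3$, then $\chi(\gamma)\pm(y-x)(\gamma)$ cannot both vanish, since $2\chi(\gamma)\ne0$. We choose the sign of $e_j$ modulo $3$ accordingly and apply (a).
\end{proof}

Put $q=n-4$. Let $L^1$ be the bundle of Lemma \ref{l:free}, with degrees $e^1_j$. For $2\le i\le q$ let $L^i$ be a bundle with degrees $e^i_j=\delta_{ij}$. We define $M^n$ as the total space of the principal $T^q$-orbibundle $L^1\times_X\dots\times_XL^q$. By Lemma \ref{l:free} it is a smooth manifold.

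There is an exact sequence $\dZ^q\to\pi_1(M)\to\pi_1^{\rm orb}(X)\to1$. Each $Z_j$ contains a sphere that projects to $\CP^1$ with degree one, so $(e^1_j,\dots,e^q_j)\in\dZ^q$ is trivial in $\pi_1(M)$. For $j=1,\dots,q$ these vectors form a basis of $\dZ^q$. Thus $\pi_1(M)\cong\Gamma$.

Now let $n\ge6$ and $0\ne\Gamma\le\dQ$. We may assume $\dZ\subset\Gamma$. Build $X$ and $M'$ as above for the group $\Gamma/\dZ$ in dimension $n-1$. Add as a last circle the flat bundle with holonomy $\Gamma/\dZ\subset\dR/\dZ$, which is of the above form with all $e_j=0$. The total space is
\[
M=(\widetilde{M'}\times\dR/\dZ)/(\Gamma/\dZ)=(\widetilde{M'}\times\dR)/\Gamma,
\]
and its fundamental group is $\Gamma$. The next section applies to both cases.

\section{The curvature of the example}\label{s:curvature}

The metric depends on neck lengths $R_j\ge16$, which we take large one after another. The constants $C,\kappa>0$ depend only on $n$. The constants $C_j,\kappa_j>0$ may depend on $j$, but not on any of the neck lengths.

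\subsection{The metric on $X$}

Using $\rho=\varphi$ as a coordinate, a round collar takes the form
\begin{equation}\label{e:neck}
c(\rho)^{-2}d\rho^2+\rho^2g_{S^3},\qquad 0<c<1,\quad c'<0 .
\end{equation}
Its radial and tangential sectional curvatures are $-cc'/\rho$ and $(1-c^2)/\rho^2$.

By (I3) there is $\bar c$ strictly between the outer slope of $Z_j$ and the inner slope of $Z_{j+1}$. Normalize both boundaries to have radius one. Continue the function $c$ of the outer collar of $Z_j$ to $c_+:[1,\infty)\to(\bar c,1)$, with $c_+'<0$ and with $c_+=\bar c+1/\rho$ for large $\rho$. Continue that of the inner collar of $Z_{j+1}$ to a nonincreasing $c_-:(0,1]\to(0,\bar c]$, equal to $\bar c$ on $(0,\frac18]$ and with $c_-'<0$ on $[\frac14,1]$. Only finitely many such functions are needed.

Fix a nonincreasing cutoff $\xi$, equal to $1$ on $[0,\frac34]$ and to $0$ on $[\frac78,1]$. With $R=R_j$, we give $\cN_j$ the metric \eqref{e:neck} on $1\le\rho\le R$, where
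\[
c(\rho)=c_-(\rho/R)+\xi(\rho/R)\big(c_+(\rho)-\bar c\big).
\]
Both summands are nonincreasing, $\kappa\le c<1$, and $\rho|c'|\le C$. Writing $\lambda$ for the least eigenvalue of the Ricci tensor, we get
\begin{equation}\label{e:neckbounds}
|\Rm|\le C\rho^{-2}\ \text{ and }\ \lambda\ge\kappa\rho^{-3}\ \text{ on }[1,R],\qquad\lambda\ge\kappa R^{-2}\ \text{ on }[R/4,R].
\end{equation}

Now scale $B_j$ by $r_j$, and scale $\cN_j$ by the resulting outer radius $s_j$ of $B_j$, where $r_0=1$ and $r_{j+1}=R_js_j$. The pieces fit together into a smooth orbifold metric $g_X$ with $\lambda>0$.

\subsection{A superharmonic function}

\begin{lemma}\label{l:v}
If each $R_j$ is large enough, there is a smooth function $v$ on $X$ with
\[
|v-1|\le\tfrac14,\qquad\Delta v<0,\qquad|\nabla^2v|\le\tfrac14\lambda,\qquad|\nabla v|^2\le\lambda .
\]
Up to an additive constant, its lift to $Z_j$ does not depend on the neck lengths.
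\end{lemma}

\begin{proof}
For $j\ge1$ take a Morse function $W$ on $Z_j$ that has no interior local maximum and that, near each boundary component, is a function of $\rho$ with positive derivative \cite[Theorem 8.1]{MilnorH}. Composing with diffeomorphisms that stretch a positive direction of the Hessian, we arrange $\Delta W>0$ at the critical points. Then $e^{\Lambda W}$ is strictly subharmonic for large $\Lambda$. The $G_j$-average $w_j$ of $-e^{\Lambda W}$ satisfies $\Delta w_j<0$, and near the boundary it is a function of $\rho$ with $w_j'<0$. On $Z_0$ let $w_0$ be the height function with its maximum at the center.

For a radial function on \eqref{e:neck}, put $\Phi=-\rho^3cw'$. Then $\Delta w=-c\rho^{-3}\Phi'$. We extend $w_j$ to the adjacent necks by extending $\Phi$, in a way that does not depend on their lengths.

On $\cN_{j-1}$, in the units of $Z_j$, take $\Phi$ nondecreasing, zero for $\rho\le\frac14$, and with $\Phi'>0$ on $[\frac12,1]$. Continue $w_j$ as a constant further inside.

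On $\cN_j$, in the units of \eqref{e:neckbounds}, take $\Phi$ bounded with $0<\Phi'\le C_j/\rho$. Add a constant to $w_j$ so that it vanishes at $\rho=R$. Then
\[
|w_j|+\rho|\nabla w_j|+\rho^2|\nabla^2w_j|\le C_j\rho^{-2}\quad\text{on }\cN_j .
\]
Multiply $w_j$ by $\xi(\rho/R)$ on this neck and extend it by zero outside.

By \eqref{e:neckbounds}, for some $C_j\ge1$ the resulting function satisfies the scale invariant bounds
\[
|w_j|\le C_j,\qquad|\nabla^2w_j|+|\nabla w_j|^2\le C_j\lambda\quad\text{on }X .
\]
Set $v=1+\sum_j\epsilon_jw_j$ with $\epsilon_j=2^{-j-3}/C_j$. On any compact set only finitely many terms are nonconstant. All assertions are now clear, except for $\Delta v<0$ on the parts $\{\rho\ge3R/4\}$ of the necks. There $|\Delta w_j|\le C_jR^{-4}$ and $\Delta w_{j+1}\le-\kappa_{j+1}R^{-2}$, so it suffices to take $R=R_j$ large.
\end{proof}

\subsection{Positivity of the Ricci curvature}

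On each $Z_j$ choose $G_j$-invariant connections for the circle bundles that are the product connections near the boundary. Extend them by the product connections over the necks. This gives connection forms $\Theta^1,\dots,\Theta^q$ on $M$, which we take flat over $B_0$. Define
\[
g=g_X+v^{2/q}\sum_{i=1}^q(\Theta^i)^2 .
\]
The idea of giving a flat fiber positive Ricci curvature through a superharmonic warping goes back to Nabonnand \cite{Nabonnand}, and is also used in \cite{WuYan}.

Where the connections are flat, $g$ is locally a warped product with warping function $u=v^{1/q}$. Its Ricci tensor has no mixed terms. The horizontal and vertical parts are
\[
\Ric_X-q\frac{\nabla^2u}{u}\ \ge\ \Ric_X-\frac{\nabla^2v}{v}\ \ge\ \frac23\lambda>0,\qquad\qquad-\frac{\Delta v}{qv}>0 .
\]
Moreover $|\Rm_g|\le C(|\Rm_X|+|\nabla^2v|+|\nabla v|^2)\le C|\Rm_X|$.

Over $B_j$, after rescaling the local fiber coordinates, $r_j^{-2}g$ is locally isometric to
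\[
g_{Z_j}+v^{2/q}\sum_i(dy^i+r_j^{-1}\alpha^i)^2,
\]
where the $\alpha^i$ are fixed $1$-forms on finitely many charts of $Z_j$. As $r_j\to\infty$ this converges smoothly to the warped product, uniformly in the additive constant of Lemma \ref{l:v}. Hence, if $R_{j-1}$ is large enough, then over $B_j$ we have $\Ric_g>0$ and, by \eqref{e:control},
\begin{equation}\label{e:blockbound}
|\Rm_g|\le Cr_j^{-2}(1+d_-)^{-2}.
\end{equation}
Here $d_-$ is measured in the unscaled block.

\subsection{Curvature decay}

Let $d$ be the distance in $X$ from the center of $B_0$. Let $\ell_j$ be its maximum on the inner boundary of $B_j$, with $\ell_0=0$. On $\cN_j$ write $\varrho=s_j\rho$. By \eqref{e:control} and $c\ge\kappa$,
\[
d\le\ell_j+r_jd_-\ \text{ on }B_j\ \ (j\ge1),\qquad d\le\ell_j+Cs_j+C\varrho\ \text{ on }\cN_j .
\]
Our last requirement on $R_j$ is that $r_{j+1}\ge\ell_j+1$. Then $1+\ell_j\le Cr_j$ for all $j$, and $r_j\le Cs_j$ by \eqref{e:control}. Consequently
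\[
1+d\le Cr_j(1+d_-)\ \text{ on }B_j,\qquad1+d\le C\varrho\ \text{ on }\cN_j .
\]
Together with \eqref{e:neckbounds} and \eqref{e:blockbound}, this gives $|\Rm_g|\le C(1+d)^{-2}$ on $M$.

Let $p$ lie over the center of $B_0$. The fibers of $M\to X$ have diameter at most $C$, so $d(p,\cdot)\le d+C$. Each neck has length at least $r_{j+1}/2\ge1/2$, so $M$ is complete. This proves Theorem \ref{t:main}, given Propositions \ref{p:toric} and \ref{p:branch}. \qed

\section{Preliminaries on circle bundles and gluing}\label{s:prelim}

\subsection{Circle bundles}

Let $g=\bar g+f^2(d\phi+\alpha)^2$, where $\bar g,f,\alpha$ are defined on the base, and put $\omega=d\alpha$. For $U=f^{-1}\partial_\phi$ and horizontal $Y$ one has (see \cite[Lemma 1.3]{GPT} or \cite[Section 5]{BNS6})
\begin{equation}\label{e:circle}
\begin{aligned}
\Ric(U,U)&=-\Delta f/f+\tfrac12f^2|\omega|^2,\\
\Ric(U,Y)&=\tfrac12\big(-f\operatorname{div}\omega(Y)+3\,\omega(Y,\nabla f)\big),\\
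\Ric(Y,Y)&=\Ric_{\bar g}(Y,Y)-\tfrac12f^2|\omega(Y,\cdot)|^2-\nabla^2f(Y,Y)/f .
\end{aligned}
\end{equation}

\subsection{Gluing and local deformation}

The following theorem is due to Perelman \cite[Section 4]{Perelman}; a detailed proof is in \cite[Theorem 2]{BWW}. The proof interpolates and mollifies only in the normal coordinate, so it preserves symmetries.

\begin{theorem}\label{t:glue}
Let two Ricci positive manifolds be glued along isometric compact boundary components. Suppose that the sum of the second fundamental forms, taken with respect to the outward normals, is positive definite. Then the metric can be smoothed in an arbitrarily small neighborhood of the interface, keeping $\Ric>0$ and invariance under any compact group that acts isometrically on both pieces compatibly with the gluing.
\end{theorem}

In particular, after scaling, a warped outer boundary can be glued to a warped inner boundary with the same link and smaller slope. The next lemma is the deformation principle of Gao--Yau \cite{GaoYau} and Wraith \cite{Wraith}.

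\begin{lemma}\label{l:jet}
Let $g,g'$ be Ricci positive metrics that agree to first order along a closed submanifold $Y$. There is a Ricci positive metric equal to $g'$ near $Y$ and to $g$ outside any given neighborhood of $Y$. It has the common symmetries of $g,g',Y$.
\end{lemma}

\begin{proof}
Let $r$ be the distance to $Y$. Take a cutoff $\xi(r)$, equal to $1$ near $0$ and supported in $r\le\eta$, with $r|\xi'|+r^2|\xi''|\le\eta$. Since $g'-g=O(r^2)$ and the Ricci tensor is affine in the second derivatives of the metric,
\[
\Ric\big(g+\xi(g'-g)\big)=(1-\xi)\Ric(g)+\xi\Ric(g')+O(\eta).\qedhere
\]
\end{proof}

We also need a version of the slowly varying cones of Colding and Naber \cite{ColdingNaber}.

\begin{lemma}\label{l:path}
Let $c_0>c_1>0$. Let $\sigma_\tau$, $0\le\tau\le1$, be a smooth path of $T^2$-invariant metrics on $S^3$ with constant volume and $\Ric>2c_0^2$. Then $[0,1]\times S^3$ has an invariant Ricci positive metric with warped boundaries. The inner one has link $\sigma_0$ and slope $c_0$. The outer one has slope $c_1$ and link equivariantly isometric to $\sigma_1$.
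\end{lemma}

\begin{proof}
Pulling back by the flow of $\nabla u_\tau$, where $\Delta u_\tau=-\frac12\tr\partial_\tau\sigma_\tau$, we may assume that the volume form is constant. We may also assume that the path is constant near its ends. On $1\le t\le e^L$ consider
\[
dt^2+\varphi^2\sigma_{(\log t)/L},\qquad\varphi(1)=1,\qquad\varphi'=c_0-(c_0-c_1)\frac{\log t}L .
\]
Then $\varphi$ is comparable to $t$, uniformly in $L$. The slices have shape operator $(\varphi'/\varphi)I+E$, where $\tr E=0$, $E=O(L^{-1}t^{-1})$, and the first derivatives of $E$ are $O(L^{-1}t^{-2})$. For unit vectors $Y$ tangent to a slice, and for large $L$,
\begin{align*}
\Ric(\partial_t,\partial_t)&=-3\varphi''/\varphi-|E|^2\ge\kappa L^{-1}t^{-2},\\
\Ric(\partial_t,Y)&=\operatorname{div}E(Y)=O(L^{-1}t^{-2}),\\
\Ric(Y,Y)&=\Ric_\sigma(Y,Y)-2(\varphi'/\varphi)^2+O(L^{-1}t^{-2})\ge\kappa t^{-2},
\end{align*}
with $\kappa>0$ independent of $L$. This form is positive definite when $L$ is large.
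\end{proof}

\section{Construction of the blocks}\label{s:blocks}

\subsection{Outline}

We first show that a cone angle less than $2\pi$ can be smoothed with an arbitrarily small loss of Ricci curvature and of density. We then put on $D_m$ a Ricci positive metric with cone angles $2\pi\beta_i$ along $F_i$, where $m\beta_1=\beta_0+\beta_2$. Its density is $\beta_0\beta_1$ at $o$ and almost $\beta_0\beta_2$ at the boundary. Removing a ball at $o$ and smoothing gives the toric blocks. For the branching blocks we remove balls along a closed geodesic in $F_1$, after a deformation that supplies positive Ricci curvature at the scale of their spacing.

\subsection{Smoothing cone angles}

Let a circle act on a compact manifold, possibly with boundary. Let $F$ be a fixed submanifold of codimension two, with local coordinates $(re^{i\phi},y)$ in which the action is generated by $\partial_\phi$. An invariant metric has \emph{cone angle} $2\pi\beta$ along $F$ if it is locally obtained from a smooth invariant metric, its \emph{unwinding}, by substituting $\beta\phi$ for $\phi$. Where two such submanifolds of a $T^2$-action cross, we make the substitution in both angles. Curvature bounds and smoothness refer to the unwindings, so they hold up to $F$.

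Let $0<\beta\le1$, and near $F$ write $g=\bar g+f^2(d\phi+\alpha)^2$. A \emph{defining function} is a function $s=e^hf$ on a tubular neighborhood of $F$, with $h$ smooth and invariant. Such functions can be patched by partitions of unity.

A smooth function $\psi(s)$ is \emph{$\eta$-admissible} if $\psi=\log(1/\beta)$ near $0$, if $\psi=0$ for $s\ge\eta$, and if $\mu=-s\psi'$ satisfies
\begin{equation}\label{e:adm}
0\le\mu\le\eta,\qquad s\mu'+\tfrac12\mu\ge-\eta s^2 .
\end{equation}
Such functions exist for every $\eta>0$. To see this, take
\[
\mu=\eta\,\xi_1(s)\,\xi_2(s)\,(1+s/\delta)^{-1/2},
\]
where $\xi_2$ cuts off from $1$ to $0$ on $[\eta/2,\eta]$, and $0\le\xi_1\le1$ is nondecreasing and vanishes near $0$. For small $\delta$, \eqref{e:adm} holds for every such $\xi_1$. Since $ds/s$ is not integrable at $0$, we can then choose $\xi_1$ so that $\int\mu\,ds/s=\log(1/\beta)$.

\begin{lemma}\label{l:smooth}
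Suppose that $\Ric_g\ge\lambda$. For small $\eta$ and any $\eta$-admissible $\psi$, the metric
\[
g_\psi=\bar g+e^{2\psi(s)}f^2(d\phi+\alpha)^2
\]
is smooth across $F$ and satisfies $\Ric\ge\lambda-C\eta$. The estimate is local. It is uniform when $\beta$ is bounded below and the unwindings and $h$ range over a $C^\infty$-compact family.
\end{lemma}

\begin{proof}
Restrict the unwinding to the hypersurface on which $re^{i\phi}$ is real, and use invariance under rotation. This shows that $\bar g$, $\alpha$, $h$ and $f/r>0$ extend smoothly to negative $r$, and are invariant under $r\mapsto-r$. In particular $\alpha$ and $f^2d\phi$ are smooth forms on the manifold.

Near $F$ we have $g_\psi=\bar g+(f/\beta)^2(d\phi+\alpha)^2$, while the unwinding is $\bar g+(f/\beta)^2(d\phi+\beta\alpha)^2$. The difference is smooth and vanishes along $F$. So $g_\psi$ is a smooth metric.

We compare \eqref{e:circle} for $f$ and for $\tilde f=e^\psi f$ on $\{s\le\eta\}$. Along $F$ the vectors $\nabla f$ and $\nabla s$ are normal, and the reflection symmetry gives $\omega(\partial_r,\cdot)=0$. Since $\nabla\tilde f=e^\psi(\nabla f-\mu e^{-h}\nabla s)$ and $e^\psi\le1/\beta$, every term of \eqref{e:circle} that contains $\omega$ is $O(s)$, for both metrics.

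For the remaining terms, differentiation gives
\begin{equation}\label{e:hess}
\frac{\nabla^2f}f-\frac{\nabla^2\tilde f}{\tilde f}=\frac{\mu(1-\mu)+s\mu'}{s^2}\,ds\otimes ds+\frac\mu s\,T,\qquad T=\nabla^2s-ds\otimes dh-dh\otimes ds .
\end{equation}
The tensor $T$ is odd under the reflection, so along $F$ it has only mixed normal and tangential components. Thus $|\tr T|\le Cs$, and $|T(Y,Y)|\le C(|ds(Y)|+s)$ for unit $Y$.

For $\eta\le\frac14$, the coefficient of $ds\otimes ds$ in \eqref{e:hess} is at least $\mu/(4s^2)-\eta$, by \eqref{e:adm}. So the trace of \eqref{e:hess} is at least $-C\eta$, and its value on $Y$ is at least
\[
\mu\Big(\frac{ds(Y)^2}{4s^2}-C\frac{|ds(Y)|}s-C\Big)-C\eta\ \ge\ -C'\eta .
\]
The lemma now follows from \eqref{e:circle}.
\end{proof}

If $g$ and $s$ are $T^2$-invariant, this operation commutes with unwinding a second angle. Several cone angles can therefore be smoothed one after another.

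We next examine the effect on a warped boundary of slope $c<1$ with link
\[
\sigma_{\beta,\hat\beta}=d\vartheta^2+\beta^2\cos^2\!\vartheta\,d\phi_1^2+\hat\beta^2\sin^2\!\vartheta\,d\phi_2^2,\qquad0\le\vartheta\le\tfrac\pi2,\quad\beta,\hat\beta\le1 .
\]
In its collar we always use $\cos\vartheta$ and $\sin\vartheta$ as defining functions.

\begin{lemma}\label{l:round}
If the cone angles are smoothed with sufficiently small parameters $\eta$, then a $T^2$-invariant cylinder can be glued to such a boundary, keeping $\Ric>0$, so that the new boundary is round. Its density can be made arbitrarily close to $c^3\beta\hat\beta$.
\end{lemma}

\begin{proof}
After smoothing, the boundary is warped with slope $c$ and link $\sigma_1$, where
\[
\sigma_\tau=d\vartheta^2+\big(\beta e^{\psi(\cos\vartheta)}\big)^{2\tau}\cos^2\!\vartheta\,d\phi_1^2+\big(\hat\beta e^{\hat\psi(\sin\vartheta)}\big)^{2\tau}\sin^2\!\vartheta\,d\phi_2^2 .
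\]
Here $\sigma_0=g_{S^3}$. Each $\sigma_\tau$ is the smoothing of $\sigma_{\beta^\tau,\hat\beta^\tau}$ by the admissible functions $\tau\psi$ and $\tau\hat\psi$, which act on disjoint sets. Lemma \ref{l:smooth} gives $\Ric_{\sigma_\tau}\ge2-C\eta>2c^2$.

We have $\Vol(\sigma_\tau)\ge\Vol(\sigma_1)$, and $\Vol(\sigma_1)\to\beta\hat\beta\Vol(g_{S^3})$ as $\eta\to0$. Shrink each $\sigma_\tau$ to the volume of $\sigma_1$, which preserves the Ricci bound. At an inner boundary, apply Lemma \ref{l:path} with both slopes slightly larger than $c$. At an outer boundary, apply it to the reversed path with both slopes slightly smaller than $c$. Then glue by Theorem \ref{t:glue}.
\end{proof}

\subsection{The model metric}

We use the Gibbons--Hawking ansatz \cite{GH,AKL} with two centers and real weights. Related metrics on the same disc bundles appear in \cite{JRZ,Zhou}.

\begin{lemma}\label{l:model}
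Let $\beta_0,\beta_2\in(0,1]$, $\beta_1=(\beta_0+\beta_2)/m$ and $0<c<1$. There is a $T^2$-invariant metric on $D_m$ with $\Ric>0$ and cone angles $2\pi\beta_i$ along $F_i$. Its boundary is the $\dZ_m$-quotient of a warped outer boundary with link $\sigma_{\beta_0,\beta_2}$ and slope $c$.
\end{lemma}

\begin{proof}
Take two points $p_1,p_2$ on the vertical axis of $\dR^3$, with $p_1$ below $p_2$. Let $(r_i,\vartheta_i,\phi)$ be spherical coordinates centered at $p_i$. Put
\[
V=\frac{\beta_2}{2r_1}+\frac{\beta_0}{2r_2},\qquad\Omega=\frac{\beta_2}2\cos\vartheta_1+\frac{\beta_0}2\cos\vartheta_2,\qquad g=Vg_{\dR^3}+V^{-1}(d\tau+\Omega\,d\phi)^2 .
\]
Since $d(\Omega\,d\phi)=*dV$, this metric is Ricci flat. We regard $(\phi,\tau)$ as ranging over $\dR^2$.

The two points cut the axis into intervals $I_0,I_1,I_2$, listed from the bottom. On them $\Omega$ takes the constant values $-\frac12(\beta_0+\beta_2)$, $\frac12(\beta_2-\beta_0)$, $\frac12(\beta_0+\beta_2)$. The Killing field $K_i=\partial_\phi-\Omega|_{I_i}\partial_\tau$ vanishes over $I_i$, and $g$ is smooth there if $K_i$ is given period $2\pi$. We have
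\[
K_0-K_1=\beta_2\partial_\tau,\qquad K_1-K_2=\beta_0\partial_\tau,\qquad\beta_0K_0+\beta_2K_2=m\beta_1K_1 .
\]

Recall that the potential $\nu/(2r)$, with $\tau$ of period $2\pi\nu$, gives flat $\dR^4$. Adding a harmonic function that is regular at the center gives a metric that is still smooth there. Hence $g$ is smooth over $p_1$, or over $p_2$, if the two adjacent fields $K_i$ are given period $2\pi$. Likewise, if $K_0$ and $K_2$ are given period $2\pi$, then $g$ is asymptotic to flat $\dR^4$ at infinity, with all derivatives.

Divide $\dR^2$ by the lattice generated by the vectors $2\pi\beta_iK_i$, which we identify with $(1,0)$, $(\frac1m,\frac1m)$, $(0,1)$. The part of the completed space over a ball of large radius $R$ has the same orbit space and isotropy groups as $D_m$. It is therefore equivariantly diffeomorphic to $D_m$ \cite{OR}, and $g$ has the required cone angles. After unwinding and rescaling, the metric and the second fundamental form of the boundary tend to those of the unit sphere in $\dR^4$ as $R\to\infty$.

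Next we make the Ricci curvature positive. The function $W_0=r_1+r_2$ is smooth in the unwindings. Its critical set is $F_1$, where it attains its minimum, and $\Delta W_0=V^{-1}(2/r_1+2/r_2)\ge4$. So $2\nabla^2W_0+(\Delta W_0)g>0$ near $F_1$. For large $\Lambda$, the function $W=e^{\Lambda W_0}$ satisfies, on all of $D_m$,
\[
2\nabla^2W+(\Delta W)g=\Lambda W\big[2\nabla^2W_0+(\Delta W_0)g+\Lambda(2\,dW_0^2+|dW_0|^2g)\big]>0 .
\]
Hence $\Ric(e^{-2\epsilon W}g)=\epsilon\big(2\nabla^2W+(\Delta W)g\big)+O(\epsilon^2)>0$ for small $\epsilon>0$.

Finally fix $c<c'<1$. Take an annulus in a round $4$-sphere whose inner boundary has radius one and slope $c'$, and whose outer boundary has slope $c$. Choose $R$ large and then $\epsilon$ small. A $C^2$-small invariant perturbation of the annulus near its inner boundary makes that boundary isometric to the unwound and rescaled $\partial D_m$. The principal curvatures of the latter are close to $1>c'$, so Theorem \ref{t:glue} applies. The gluing is $T^2$-invariant, so we can restore the cone angles and divide by $\dZ_m$.
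\end{proof}

\subsection{Proof of Proposition \ref{p:toric}}

Take $\beta_2=\frac12$ and $\beta_0<\frac12$ slightly larger than $2\theta'$. Then $\beta_1<1$, and by the hypothesis on $\theta$,
\[
\beta_0\beta_1=\beta_0(\beta_0+\tfrac12)/m<\theta,\qquad\beta_0\beta_2>\theta' .
\]
Apply Lemma \ref{l:model} with $c^3\beta_0\beta_2>\theta'$. In normal coordinates at $o$, the unwinding agrees to first order with the round metric of $S^4$. By Lemma \ref{l:jet} we may assume that the two coincide near $o$.

Remove a small ball about $o$. This creates a warped inner boundary with link $\sigma_{\beta_0,\beta_1}$ and slope less than one. Smooth the three cone angles in turn by Lemma \ref{l:smooth}, apply Lemma \ref{l:round} at both boundaries, and scale the inner radius to one. \qed

\subsection{Proof of Proposition \ref{p:branch}}

Apply Lemma \ref{l:model} with $\beta_0=\beta_2=1$ and $c^3>\theta'$. The outer boundary is round and will not be modified. The only cone angle is $2\pi\beta$ along $F_1$, where $\beta=2/m<\theta$.

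The surface $F_1$ is totally geodesic in the unwindings, so its longest $T^2$-orbit is a closed geodesic. Let $\ell$ be its length. In Fermi coordinates along this geodesic the unwinding is Euclidean to first order, and so is the round metric along a great circle of $S^4$. By Lemma \ref{l:jet} we may assume that, for $t\le t_0\le\frac1{10}$, the metric is
\begin{equation}\label{e:tube}
dt^2+\sin^2\!t\;\sigma+\cos^2\!t\;dz^2,\qquad\sigma=d\vartheta^2+\beta^2\sin^2\!\vartheta\,d\phi^2,\quad0\le\vartheta\le\pi .
\end{equation}
Here $t$ is the distance to the geodesic and $F_1=\{t\sin\vartheta=0\}$. The torus acts by translations in $(z,\phi)$. The slices $z=0$ and $z=\ell$ are identified by a rotation in $\phi$.

\subsubsection{Concentrating Ricci curvature along the geodesic}
For $0<\epsilon\le\frac1{100}$ and $\delta>0$ define
\[
u=\Big(1+\frac{t^2}{\delta^2}\Big)^{-1/4},\qquad Q=\frac{u^5}{\delta^2},\qquad f=\cos t+\epsilon u,\qquad\varphi=\int_0^t(f-\epsilon),
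\]
and consider
\begin{equation}\label{e:gdelta}
g_\delta=dt^2+\varphi^2\sigma+f^2dz^2 .
\end{equation}
Its unwinding is smooth at $t=0$, because $f$ is even, $\varphi$ is odd and $\varphi'(0)=1$. We have $u'=-\frac12tQ$ and $-\frac12Q\le u''\le\frac34Q$. Therefore, on $[0,t_0]$,
\[
0.98\le\varphi'\le1,\qquad0.99\le f\le1.01,\qquad-f'=-\varphi''\ge\tfrac12\epsilon tQ,\qquad f''\le\tfrac34\epsilon Q .
\]
If $K$ denotes the Gauss curvature of $\sigma$, the Ricci eigenvalues of \eqref{e:gdelta} are
\begin{equation}\label{e:ricdelta}
\begin{gathered}
-2\frac{\varphi''}\varphi-\frac{f''}f\ge\frac{\epsilon Q}5,\qquad-\frac{f''}f-2\frac{f'\varphi'}{f\varphi}\ge\frac{\epsilon Q}5,\\
\frac{K-\varphi'^2}{\varphi^2}-\frac{\varphi''}\varphi-\frac{f'\varphi'}{f\varphi}\ge\frac{K-\varphi'^2}{\varphi^2}+\frac{\epsilon Q}2 .
\end{gathered}
\end{equation}
At present $K=1$, so $\Ric\ge\epsilon Q/5$.

On $[t_0/2,t_0]$ the metrics \eqref{e:tube} and \eqref{e:gdelta} differ by $O(\epsilon)$ in $C^2$, uniformly in $\delta$. Fix $\epsilon$ so small that interpolating between them there, with a fixed cutoff, gives $\Ric\ge1$. We obtain metrics on $D_m$ that equal $g_\delta$ for $t\le t_0/2$. Call the complement of $\{t<t_0/2\}$ the \emph{outer region}. There the metrics converge smoothly as $\delta\to0$, and their Ricci curvature has a uniform positive lower bound.

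\subsubsection{Removing the balls}
Take $\delta=\delta_0/k$, where $\delta_0$ is small and independent of $k$. Call $\{t\le2\delta\}$ the \emph{core}. In the coordinates $(t/\delta,z/\delta)$, the metrics $\delta^{-2}g_\delta$ converge smoothly on the core, as $\delta\to0$, to a metric $g_*$. By \eqref{e:ricdelta} it has $\Ric>0$. The $k$ points $z\in\frac\ell k\dZ$ of the geodesic have rescaled spacing $\ell/\delta_0$, which we take larger than $4$.

In the box $\{t\le\delta,\ |z|\le\delta\}$ interpolate between $\delta^{-2}g_\delta$ and $g_*$, so that the rescaled metric equals $g_*$ on the box of half the size. For small $\delta_0$ this keeps the rescaled Ricci curvature uniformly positive. By Lemma \ref{l:jet}, make the unwinding of $g_*$ round near the center, and remove a small ball. This creates a warped inner boundary with link $\sigma_{1,\beta}$ and slope less than one. In rescaled units its collar is independent of $k$.

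These modifications are $H$-invariant, so $T_k$ transports them to all $k$ points. Modulo $T_k$, the rescaled cores form a precompact family with uniformly positive Ricci curvature.

\subsubsection{Smoothing uniformly in $k$}
Choose a $T_k$-invariant defining function $s$ for $F_1$ that equals $\sin\vartheta$ on $\{\frac32\delta\le t\le t_0\}$ and is the function required by Lemma \ref{l:round} in the inner collars. We take it independent of $k$ in the outer region, and independent of $k$ in the rescaled coordinates of the core.

If $\eta$ is small, then by Lemma \ref{l:smooth} a single $\eta$-admissible $\psi$ keeps $\Ric>0$ on the core and on the outer region, for every $k$.

In the remaining region $\{2\delta\le t\le t_0/2\}$ the smoothing replaces $\sigma$ in \eqref{e:gdelta} by a fixed smooth metric $\sigma_\psi$. By Lemma \ref{l:smooth} it has $K\ge1-C\eta$. In this region $\varphi'\le1-\epsilon(1-5^{-1/4})$. So $K>\varphi'^2$ for small $\eta$, independently of $k$, and \eqref{e:ricdelta} again gives $\Ric>0$.

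Fix $\psi$, and use Lemma \ref{l:round} to attach the same cylinder at each inner boundary. The inner boundaries become round, with density less than $\theta$ and radius a fixed multiple of $\delta$.

\subsubsection{The curvature bounds}
All constants are now independent of $k$. On the core and the attached cylinders, $|\Rm|\le C\delta^{-2}$ and $d_-\le C\delta$. On the outer region, $|\Rm|\le C$ and $d_-\le C$. In between, $\varphi\ge0.98\,t$ and $Q\le t^{-2}$. As $\sigma_\psi$ is fixed, \eqref{e:gdelta} gives $|\Rm|\le Ct^{-2}$ there, while $d_-\le Ct$.

Thus $|\Rm|\le C(\delta+d_-)^{-2}$ and $\delta+d_-\le C$ everywhere, and the outer radius does not depend on $k$. Scaling the inner radius to one gives \eqref{e:control}. This proves Proposition \ref{p:branch} and completes the proof of Theorem \ref{t:main}. \qed

\end{document}
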